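\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tmix}{T_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[The Lifshitz law for random surfaces]{The Lifshitz law for the Discrete Gaussian and Solid-On-Solid surfaces}
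\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider Glauber dynamics for the 2D Discrete Gaussian (DG) or Solid-On-Solid (SOS) model on an $L\times L$ box with zero boundary conditions and no floor, at a large fixed inverse-temperature. Caputo, Lubetzky, Martinelli, Sly and Toninelli (2014) bounded the mixing time of SOS by $\exp(L^{1/2+o(1)})$ and predicted that it is polynomial in $L$.

We prove this for both models. From initial heights up to $L^{2/3}$ the mixing time is $L^{2+o(1)}$, in agreement with the Lifshitz law, and from heights up to $L$ it is at most $L^{7/3+o(1)}$. It follows that in the flat phase on $\Z^2$ the time correlations of the height decay at a stretched exponential rate. The results hold for every Hamiltonian $\sum|\nabla\eta|^p$ with $1\le p<\infty$. The main step is to translate a level line by one lattice unit using single-site moves that cross almost no energy barrier.
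\end{abstract}
\maketitle

\section{Introduction}

Fix $1\le p<\infty$ and $\beta>0$. For a finite $\Lambda\subset\Z^2$, consider the distribution over height functions $\eta:\Z^2\to\Z$ equal to a boundary condition $\xi$ off $\Lambda$ given by
\begin{equation}
\pi^\xi_\Lambda(\eta)\propto e^{-\beta\cH(\eta)}\,,\qquad \cH(\eta)=\sum_{x\sim y}|\eta_x-\eta_y|^p\,,
\end{equation}
where the sum is over bonds that meet $\Lambda$. The case $p=2$ is the \emph{Discrete Gaussian} (DG) model and $p=1$ is the \emph{Solid-On-Solid} (SOS) model. We omit $\xi$ when it is zero, and write $\Lambda_L=\{1,\ldots,L\}^2$. For large $\beta$ the surface is flat, and $\pi_\Lambda$ tends to a limit $\pi$ as $\Lambda\uparrow\Z^2$ \cite{BW}.

The flat phase is well understood in equilibrium. For the DG model, Lubetzky, Martinelli and Sly \cite{LMS} showed that high points are the tips of harmonic pinnacles, with
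\begin{equation}\label{eq:pinnacle}
\pi(\eta_0\ge h)=\exp\big[-(2\pi\beta+o(1))h^2/\log h\big]\,.
\end{equation}
They deduced two-point concentration for the maximum and for the height of the surface above a floor. Chen and Lubetzky \cite{CL1,CL2} later found the fluctuations and the limit shape of the level lines above the floor.

Much less is known about how this equilibrium is reached. In the (heat-bath) \emph{Glauber dynamics}, each height is resampled at rate one from its conditional law given its neighbors.
\begin{question}\label{q:mix}
How long does a surface that starts far from equilibrium take to become flat?
\end{question}
\begin{question}\label{q:auto}
In the flat phase, how fast does the height at a site forget its past?
\end{question}

The \emph{Lifshitz law} \cite{Lif,HF} predicts that level lines move by curvature, so that the answer to Question~\ref{q:mix} in $\Lambda_L$ should be about $L^2$. This was proved, up to logarithms, for one-dimensional SOS interfaces and for monotone surfaces \cite{MS,CMT}, and for the Ising model in two and three dimensions at zero temperature \cite{CMST}. For the $(2+1)$-dimensional SOS model at large fixed $\beta$, Caputo et al.~\cite{CLMST} showed that a floor at height zero makes the mixing time exponential in $L$. With heights confined instead to $[-n,n]$, where $\log L\le n\le L$, they obtained the bound $\exp(L^{1/2+o(1)})$ and predicted a polynomial one \cite[Theorem~3 and the text after it]{CLMST}. We know of no later improvement, for SOS or for the DG model.

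The closest progress concerns the planar Ising model with plus boundary conditions. There the bound $\exp(L^{1/2+o(1)})$ of \cite{Mar} was improved to $\exp(L^\epsilon)$ in \cite{MT} and to $L^{O(\log L)}$ in \cite{LMST}, and Ganguly and Gheissari \cite{GG} recently obtained a polynomial bound. We do not use these results. A surface differs from the Ising model in that its gradients are unbounded, it has many level lines to remove, and no boundary condition is extremal.

\subsection{Mixing time in a box}
Let $P_t$ be the semigroup of the dynamics on $\Lambda_L$ with zero boundary conditions. Since heights are unbounded, we restrict the initial state and set
\[
\tmix(L,n)=\inf\Big\{t:\max_{\|\eta\|_\infty\le n}\|P_t(\eta,\cdot)-\pi_{\Lambda_L}\|_{\mathrm{TV}}\le\tfrac14\Big\}\,.
\]
We write $\Xi(L)$ for a factor $(\log L)^K\exp[K(\log L)^{1-1/p}]$ with $K=K(p,\beta)$. It is always $L^{o(1)}$, and for SOS it is polylogarithmic.

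\begin{maintheorem}\label{thm:mix}
Fix $1\le p<\infty$ and $\beta$ large enough. For all large $L$ and $\log L\le n\le L$,
\[
\frac{L^2}{\log^{25}L}\le\tmix(L,n)\le\Xi(L)\big(L^2+nL^{4/3}\big)\,.
\]
In particular, $\tmix(L,n)=L^{2+o(1)}$ for $n\le L^{2/3}$. The same bounds hold for the mixing time of the model with heights confined to $[-n,n]$.
\end{maintheorem}

The last assertion confirms the prediction of \cite{CLMST} for every $n$ considered there. (Time is discrete in \cite{CLMST}, which adds a factor of $L^2$.) Note that $L^{2/3}$ levels are removed in essentially the time needed for one.

\subsection{Time correlations in infinite volume}
Our second result addresses Question~\ref{q:auto}. The better exponent for the DG model comes from \eqref{eq:pinnacle}.

\begin{maintheorem}\label{thm:auto}
Fix $1\le p<\infty$ and $\beta$ large enough, and let $\eta(t)$ be the Glauber dynamics on $\Z^2$ started from $\pi$. Then
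\[
|\Cov(\eta_0(0),\eta_0(t))|\le\exp\big(-t^{3/10-o(1)}\big)\qquad\text{as }t\to\infty\,.
\]
For the DG model, $3/10$ may be replaced by $1/3$.
\end{maintheorem}

\subsection{Ideas from the proofs}
Consider one level line crossing a strip of width $\ell$, and raise both of its endpoints by one unit. The new equilibrium is a translate of the old one. We carry one to the other by shifting the line piece by piece from left to right, resampling the small contours nearby as we go. A truncation argument shows that each piece can be straightened and rebuilt without raising the energy. The result is a flow of energy about $\ell$ between the two measures (Proposition~\ref{prop:transport}). This implies that if the endpoints are raised by $h$ units during a time much longer than $h^2\ell$, then the line follows them. No bound on its spectral gap is needed.

Now take a level line with radius of curvature $s$. On a window of length $\ell\approx s^{2/3}$, its distance $\ell^2/s$ from the chord exceeds the equilibrium fluctuations $\sqrt\ell$. So the line advances by about $s^{1/3}$ in time about $s^{4/3}$, which is the speed $1/s$ of the Lifshitz law. Lines that are $s^{1/3+o(1)}$ apart can move simultaneously, which explains the threshold $L^{2/3}$.

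The last $O(\log L)$ levels need another argument. A fluctuating surface at a low level dips below zero, so it does not dominate the boundary condition. We instead create these level lines at the four corners of the box and enlarge them self-similarly, using strips whose sides lie on the walls.

Several ingredients are borrowed. The use of curved barriers follows Caputo, Martinelli and Toninelli \cite{CMT}. Our polymers are the disagreement polymers of \cite{CL1}, and their expansion into decorated pieces follows the standard scheme of \cite{DKS}. Log-concavity is derived from the lattice condition in the spirit of \cite{She}. Bounding the lag of a slowly changing chain by the transport cost of its equilibria is an idea from the theory of annealing \cite{GTC,HJLWZ}; see also \cite{HMRW} for weak Poincar\'e inequalities in that setting. The lower bound is an entropic form of the Varopoulos--Carne argument.

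\subsection{Open problems}
For $L^{2/3}\ll n\le L$ our bounds do not match. We expect $L^{2+o(1)}$ there too, but the level lines would then interact, and one would have to understand tilted phases. It would also be interesting to treat all $\beta$ above the roughening point, and the restricted model $p=\infty$. By analogy with \cite{HF}, the exponent in Theorem~\ref{thm:auto} should be $1/2$.

\subsection{Organization}
In \S\ref{sec:flat} we study the flat phase, and in \S\ref{sec:line} a single level line. The upper bound of Theorem~\ref{thm:mix} is proved in \S\ref{sec:upper}. The lower bound, the confined model and Theorem~\ref{thm:auto} are treated in \S\ref{sec:rest}.

\section{The flat phase}\label{sec:flat}

Throughout, $\beta$ is large and $\epsilon_\beta$ denotes a quantity that tends to $0$ as $\beta\to\infty$. In \S\ref{sec:flat}--\ref{sec:line}, the constants $c,C$ and those in $O(\cdot)$ do not depend on $\beta$. The constant in $\Xi$ may change from line to line. The scales $L,N,\ell,s$ are large in terms of $p$ and $\beta$. Sites are written $x=(x_1,x_2)$, and $\partial D$ is the external boundary of $D$.

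\subsection{The monotone coupling}
Give each site a rate-one Poisson clock on $\mathbb R$, and each ring a uniform variable $u$. At a ring, the height is reset to the $u$-quantile of its conditional law. All copies of the dynamics use the same clocks and variables. By convexity,
\begin{equation}\label{eq:lattice}
\cH(\eta\vee\eta')+\cH(\eta\wedge\eta')\le\cH(\eta)+\cH(\eta')\,.
\end{equation}
Thus FKG holds and the update is increasing in the neighboring heights. The update also commutes with adding a constant to all heights.

In a rectangle $D$ with a fixed boundary condition, two ordered copies have the same limiting law, so they coalesce almost surely. Hence so do any two copies. It follows that the copy started at time $-t$ converges in probability, as $t\to\infty$, to a \emph{stationary process} that is a function of the past updates. Stationary processes are ordered as their boundary conditions are. Let $Z^D$ be the one with zero boundary conditions, so that $Z^D+k$ is the one with boundary conditions $k$.

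Suppose that an event about the values of such processes on a set $S$ has probability $\delta$ at a fixed time. By considering the instants just before the rings in $S$, we get
\begin{equation}\label{eq:times}
\P(\text{the event occurs at some time in }[0,t])\le(1+t|S|)\,\delta\,.
\end{equation}

For $\mu=\pi_D^\xi$, the Dirichlet form is $\cE(f)=\sum_x\mu(\Var_xf)$, where $\Var_x$ is the conditional variance given all other heights. Put
\[
\cD_x(f)=\sum_\eta\min\{\mu(\eta),\mu(\eta+\delta_x)\}\,\big(f(\eta+\delta_x)-f(\eta)\big)^2\,.
\]
Then
\begin{equation}\label{eq:dir}
\sum_x\cD_x(f)\le4\cE(f)\,,\qquad 2t\,\cE(P_tf)\le\mu(f^2)-\mu\big((P_tf)^2\big)\,.
\end{equation}
The first bound follows by inserting the conditional mean of $f$, and the second holds since $\cE(P_tf)$ decreases in $t$.

\subsection{Polymers}
Let $D^*$ be the set of corners of the unit squares centered at the sites of the rectangle $D$. The \emph{current} of $\eta$ puts a flow of size $|\eta_x-\eta_y|$ on the dual edge of each bond $xy$ that meets $D$, directed so that the higher site is on its left. With zero boundary conditions the current has no divergence. Its connected components, with their flows, are called \emph{polymers}.

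A polymer $\gamma$ is the current of a unique finitely supported function $\phi_\gamma$. Write $V(\gamma)$ for its vertex set and $|\gamma|=\cH(\phi_\gamma)$. The diameter of $\gamma$ and $\|\phi_\gamma\|_\infty$ are at most $|\gamma|/2$. The map $\{\gamma_i\}\mapsto\sum\phi_{\gamma_i}$ identifies families of vertex-disjoint polymers in $D^*$ with configurations, and the energies add. A connected flow is traced by a walk that crosses each edge as many times as the size of its flow. So at most $4^{n+1}$ polymers of energy $n$ pass through a given vertex.

Call a set $U$ of dual vertices \emph{anchored} if it is connected and contains the complement of $D^*$. Let $\Omega_U$ be the set of configurations whose polymers avoid $U$. Let $\nu_U$ be the Gibbs measure on $\Omega_U$ and $\cZ_U$ its partition function. Erasing polymers gives
\begin{equation}\label{eq:peierls}
\nu_U(\gamma_1,\ldots,\gamma_k\text{ are present})\le e^{-\beta\sum|\gamma_i|}\,,
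\end{equation}
and summing this bound yields
\begin{equation}\label{eq:tails}
\cZ_U\le e^{\epsilon_\beta}\cZ_{U\cup\{v\}}\,,\qquad \pi_D(|\eta_x|\ge m)\le2e^{-\beta m/2}\,.
\end{equation}
By symmetry, every height has mean zero under $\nu_U$.

\begin{lemma}\label{lem:screen}
Let $D\subset\Lambda$ be rectangles, and let $x\in D$ be at distance at least $m$ from $\Lambda\setminus D$. Then $\P(Z^D_t(x)\ne Z_t^\Lambda(x))\le Ce^{-m}$.
\end{lemma}
\begin{proof}
Let $B=\partial D\cap\Lambda$, and let $Z^+$ be the stationary process for $\pi^+=\pi_\Lambda(\cdot\mid\eta\ge0\text{ on }B)$. It dominates $Z^\Lambda$, and it dominates $Z^D$ on $D$. Both of these have mean zero, so the probability in question is at most
\[
2\,\E Z^+_t(x)=2\sum_\gamma\phi_\gamma(x)\,\pi^+(\gamma\text{ is present})\,.
\]
Let $B_\gamma=\{y\in B:\phi_\gamma(y)\ne0\}$. If $B_\gamma=\emptyset$, the terms of $\gamma$ and $-\gamma$ cancel. The other nonzero terms have $|\gamma|\ge m$. Erasing $\gamma$ shows that
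\[
\pi_\Lambda(\gamma\text{ is present},\ \eta\ge0\text{ on }B)\le e^{-\beta|\gamma|}\pi_\Lambda(\eta\ge0\text{ on }B\setminus B_\gamma)\,,
\]
and by FKG the last probability is at most $2^{|B_\gamma|}\pi_\Lambda(\eta\ge0\text{ on }B)$. Since $B$ consists of at most four segments, $|B_\gamma|\le2|\gamma|$. Hence $\pi^+(\gamma\text{ is present})\le(4e^{-\beta})^{|\gamma|}$, and we sum over $\gamma$.
\end{proof}

\subsection{Paths without energy barriers}
Let $Q$ be a rectangle, and let $Q^+$ be $Q$ enlarged by one site in every direction. A \emph{staircase} is a function $j+\ind_E$ on $Q^+$, where $j\in\Z$ and $E$ is a (possibly empty) up-set for the coordinatewise order. Its current in $Q^*$ is either empty or a monotone lattice path with both ends on the perimeter.

\begin{lemma}\label{lem:straight}
Let $g_0$ be a staircase or the mirror image of one, and let $\phi=g_0$ on $Q^+\setminus Q$. There is a sequence $\phi=\psi_0,\ldots,\psi_J=g_0$ with the following properties.
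\begin{enumerate}
\item $\psi_{j+1}-\psi_j=\pm\delta_{x_j}$, and every height moves monotonically.
\item $\cH(\psi_j)\le\cH(\phi)$ for all $j$.
\item The currents of $\psi_j$ and $\psi_{j+1}$, and the square around $x_j$, are covered by the currents of $\phi$ and $g_0$ and two monotone paths crossing $Q^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry assume that $g_0$ is a staircase. Every staircase $g$ minimizes $\cH$ among the functions that agree with it off $Q$. Indeed, the energy along a row or a column is at least the total increment, with equality for $g$. If $g\ge g_0$, then $\phi\vee g=g$ off $Q$, and so \eqref{eq:lattice} gives $\cH(\phi\wedge g)\le\cH(\phi)$.

Let $g$ descend through staircases, one site at a time, from a large constant to $g_0$. Then $\phi\wedge g$ moves from $\phi$ to $\phi'=\phi\wedge g_0$. Next let $g$ ascend from a very negative constant to $g_0$. Then $\phi'\vee g$ moves from $\phi'$ to $g_0$, with energy at most $\cH(\phi')$ by the same argument. Delete repetitions. The two paths in (3) are the currents of $g$ just before and just after the move.
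\end{proof}

A \emph{state} is a pair $(\psi,U)$, where $\psi$ is a configuration with some boundary condition and $U$ is an anchored set containing all vertices of its current. Let $\rho_{\psi,U}$ be the law of $\psi+\omega$ with $\omega\sim\nu_U$. Note that $\cH(\psi+\omega)=\cH(\psi)+\cH(\omega)$. A \emph{chain} is a sequence of states in which each step is of one of two kinds:
\begin{itemize}
\item a \emph{flip} changes $\psi$ by $\pm1$ at a site whose four corners are in $U$;
\item a \emph{clearing} adds one vertex to $U$ or removes one.
\end{itemize}

Lemma~\ref{lem:straight} produces chains as follows. Suppose that the current of $\phi$ in $Q^*$ has energy $O(n)$ and lies in a connected set of $O(n)$ vertices that meets the perimeter, and that $Q$ has sides $O(n)$. Let $S_j$ be the union of this set, the perimeter, the current of $g_0$ and the two paths in (3). It is connected and has size $O(n)$. Make the $j$th flip with $S_j$ included in $U$. Then pass from $S_j$ to $S_j\cup S_{j+1}$ and on to $S_{j+1}$, one vertex at a time and through connected sets. The resulting chain has $O(n^4)$ steps.

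For a bounded function $f$, define
\[
\cG_x(\psi,U)=\sum_\omega\min\{\nu_U(\omega),\nu_U(\omega+\delta_x)\}\big(f(\psi+\omega+\delta_x)-f(\psi+\omega)\big)^2\,.
\]

\begin{lemma}\label{lem:clear}
Let $(\psi,U)$ be a state, let $v\notin U$ be adjacent to $U$, and put $\Sigma=\sum_xe^{-|x-v|}\cG_x(\psi,U)^{1/2}$. Then
\begin{equation}\label{eq:clear}
|\rho_{\psi,U}f-\rho_{\psi,U\cup\{v\}}f|\le\Sigma\,,
\end{equation}
and for every polymer $\gamma$ through $v$ that avoids $U$,
\begin{equation}\label{eq:erase}
|\rho_{\psi+\phi_\gamma,U\cup V(\gamma)}f-\rho_{\psi,U\cup\{v\}}f|\le e^{(\beta/2+C)|\gamma|}\,\Sigma\,.
\end{equation}
\end{lemma}
\begin{proof}
Replacing $f$ by $f(\psi+\cdot)$, we may take $\psi=0$. Conditioning on the polymer through $v$ and using \eqref{eq:peierls} shows that \eqref{eq:erase} implies \eqref{eq:clear}, since $\sum_{\gamma\ni v}e^{-(\beta/2-C)|\gamma|}\le1$. By induction on the number of vertices outside $U$, it therefore suffices to prove \eqref{eq:erase} assuming \eqref{eq:clear} for all anchored sets containing $U\cup\{v\}$.

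Let $n=|\gamma|$. Apply Lemma~\ref{lem:straight} to $\phi_\gamma$ in the bounding box of its support, with $g_0=0$. This gives a chain of $O(n^4)$ steps from $(\phi_\gamma,U\cup V(\gamma))$ to $(0,U\cup\{v\})$. Each of its states $(\psi',U')$ has $U'\supset U\cup\{v\}$, $|U'\setminus U|=O(n)$ and $\cH(\psi')\le n$.

Since $U$ is connected to infinity and avoids $\gamma$, no site where $\phi_\gamma\ne0$ has a corner in $U$. As $\psi'$ vanishes wherever $\phi_\gamma$ does, $\psi'\in\Omega_U$. So by \eqref{eq:tails}, for $\omega\in\Omega_{U'}$,
\[
\nu_{U'}(\omega)=e^{\beta\cH(\psi')}\frac{\cZ_U}{\cZ_{U'}}\,\nu_U(\psi'+\omega)\le e^{(\beta+C)n}\,\nu_U(\psi'+\omega)\,.
\]
Hence $\cG_x(\psi',U')\le e^{(\beta+C)n}\cG_x(0,U)$. By the same bound and Cauchy--Schwarz, a flip at $x$ changes the mean of $f$ by at most $e^{(\beta+C)n/2}\cG_x(0,U)^{1/2}$. The clearings are bounded by the induction hypothesis. All steps take place within distance $O(n)$ of $v$, so each contributes at most $e^{(\beta/2+C)n}\Sigma$. Summing over the steps gives \eqref{eq:erase}.
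\end{proof}

\subsection{Relaxation from typical configurations}
The next lemma will turn a constant probability of success into a high one.

\begin{lemma}\label{lem:forget}
Let $D$ be a rectangle with sides at most $N$ and zero boundary conditions. If $|f|\le1$, then
\[
\pi_D\big(|P_{N^2}f-\pi_Df|\big)\le N^{-400}\,.
\]
Consequently, let $I_1,\ldots,I_J$ be time intervals at distance at least $N^2$ from each other. If the event $F_j$ is determined by $Z^D$ at the start of $I_j$ and by the updates during $I_j$, then
\begin{equation}\label{eq:boost}
\P\big(F_1\cap\cdots\cap F_J\big)\le\prod_j\P(F_j)+JN^{-400}\,.
\end{equation}
\end{lemma}
\begin{proof}
Go through the vertices $v\in D^*$ in lexicographic order, revealing the polymer through $v$ if there is one. Just before $v$ is examined, the conditional law is $\rho_{\psi,U}$, where $\psi$ is the sum of the revealed polymers and $U$ is anchored. Either $v\in U$ or $v$ is adjacent to $U$.

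Consider the Doob martingale of $f$. Use \eqref{eq:peierls}, together with \eqref{eq:erase} for $|\gamma|\le r$ and the bound $|f|\le1$ otherwise. The conditional variance of the increment at $v$ is then at most
\[
C^r\sum_xe^{-|x-v|}\cG_x(\psi,U)+e^{-\beta r/2}\,.
\]
For fixed $v$, different histories contribute different terms of $\cD_x(f)$, so $\E\,\cG_x(\psi,U)\le\cD_x(f)$. Sum over $v$ and take $r=c\log N$. For large $\beta$ this gives
\[
\Var(f)\le\sqrt N\,\cE(f)+N^{-900}\,.
\]
Applying this to $P_Nf$ and using \eqref{eq:dir}, we get $\Var(P_Nf)\le\frac12\Var(f)+N^{-900}$. Iterating $N$ times proves the first claim. The second follows by the Markov property and induction on $J$.
\end{proof}

\section{Translating a level line}\label{sec:line}

In this section $D$ is a rectangle with columns $1,\ldots,\ell$ and height at most $100\ell$. The boundary condition $\xi_{a,b}$ is $\ind_{\{x_2>a\}}$ on column $0$ and $\ind_{\{x_2>b\}}$ on column $\ell+1$. It is $1$ above $D$ and $0$ below it. We assume that $|b-a|\le4\ell$ and that $D$ extends at least $\ell$ rows above and below both $a$ and $b$. Write $\mu_{a,b}$, $\cZ^{a,b}$ and $\cE_{a,b}$ for the Gibbs measure, partition function and Dirichlet form. Let $\cZ^0$ be the partition function for zero boundary conditions.

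The current now has a unit source on the left side and a unit sink on the right. The component $\Gamma$ joining them is the \emph{interface}. Let $\phi_\Gamma$ be the configuration whose current is $\Gamma$, and let $U_\Gamma$ be the union of $V(\Gamma)$ and the complement of $D^*$. Given $\Gamma$, the law of the configuration is $\rho_{\phi_\Gamma,U_\Gamma}$.

\subsection{Equilibrium estimates}
By the cluster expansion of Koteck\'y and Preiss \cite{KP}, there is a translation-invariant function $\Phi$ on finite connected sets $A$ of dual vertices such that
\[
\log\cZ_U=\sum_{A\cap U=\emptyset}\Phi(A)\,,\qquad|\Phi(A)|\le e^{-\beta|A|/2}\,.
\]
Let $S^*$ be the infinite vertical strip of dual vertices with the same columns as $D^*$. For an interface in $S^*$, put
\[
q(\Gamma)=\exp\Big[-\beta\cH(\Gamma)-\sum_{A\subset S^*:\,A\cap V(\Gamma)\ne\emptyset}\Phi(A)\Big]=e^{-(\beta\pm\epsilon_\beta)\cH(\Gamma)}\,.
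\]
Let $\Upsilon_j$ be the total weight of the interfaces from a given source with $b-a=j$. Let $\sP$ be the law proportional to $q$ for the given $a,b$.

At most $4^{n+1}$ interfaces have energy $n$, and the minimal energy is $\ell+|b-a|$. So under both $\sP$ and $\mu_{a,b}$, for $m\ge\ell$, the energy $\cH(\Gamma)$ exceeds its minimum by $m$ or more with probability at most $e^{-m}$. An interface with excess less than $\ell$ stays at distance $\ell/3$ from the top and bottom of $D$. For all interfaces that far away and of energy $O(\ell)$,
\begin{equation}\label{eq:strip}
q(\Gamma)=(1+O(e^{-\ell}))\,e^{-\beta\cH(\Gamma)}\frac{\cZ_{U_\Gamma}}{\cZ^0}\,,\quad\text{and so}\quad\Upsilon_{b-a}=(1+O(e^{-\ell}))\frac{\cZ^{a,b}}{\cZ^0}\,.
\end{equation}
In particular, the two laws of $\Gamma$ are within $O(e^{-\ell})$ in total variation.

\begin{lemma}\label{lem:logconcave}
The sequence $\Upsilon_j$ is even and log-concave. There is $c_1\in(0,1)$, independent of $\beta$, such that $0\le\log(\Upsilon_j/\Upsilon_{j+1})\le\beta-c_1$ for $0\le j\le5\ell$.
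\end{lemma}
\begin{proof}
Evenness follows by reflection. The maximum and minimum of $\xi_{a+1,b}$ and $\xi_{a,b+1}$ are $\xi_{a,b}$ and $\xi_{a+1,b+1}$. So \eqref{eq:lattice} and the four functions theorem \cite{AD} give
\[
\cZ^{a+1,b}\cZ^{a,b+1}\le\cZ^{a,b}\cZ^{a+1,b+1}\,.
\]
Divide by $(\cZ^0)^2$ and let the height of $D$ tend to infinity to get log-concavity.

Put $\lambda=\log(\Upsilon_j/\Upsilon_{j+1})\ge0$, and let $J>5$ be an integer. Counting monotone paths on the left, and using log-concavity in the middle,
\[
J^\ell e^{-(\beta+\epsilon_\beta)(J+1)\ell}\le\Upsilon_{J\ell}\le\Upsilon_je^{-\lambda(J\ell-j)}\le C^\ell e^{-\beta(\ell+j)-\lambda(J\ell-j)}\,.
\]
Choose $J\ge e^2C$, and then $\beta$ so large that $\epsilon_\beta(J+1)\le1$. This gives $\beta-\lambda\ge1/J$.
\end{proof}

Hence we can fix $\lambda$ with $|\lambda|\le\beta-c_1$ such that
\begin{equation}\label{eq:mode}
\Upsilon_je^{\lambda j}\text{ is maximal at }j=b-a\,.
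\end{equation}

We next cut the interface into pieces. For a finite connected set $A$ in the whole dual lattice that meets $V(\Gamma)$, let
\[
\Psi(A)=\exp\Big[|A\cap V(\Gamma)|\,e^{-\beta|A|/2}-\Phi(A)\ind_{\{A\subset S^*\}}\Big]-1\in\big[0,e^{-\beta|A|/3}\big]\,.
\]
With $c_0=\sum_{A\ni v}e^{-\beta|A|/2}\le\epsilon_\beta$, we have
\[
q(\Gamma)=e^{-\beta\cH(\Gamma)-c_0|V(\Gamma)|}\prod_A(1+\Psi(A))\,.
\]
Expanding the product makes $\sP$ the marginal of a law, also denoted by $\sP$, on interfaces equipped with a finite family of \emph{decorations} $A$.

A column $1\le k\le\ell$ is a \emph{cut} if the line $x_1=k$ is crossed by exactly one edge of $\Gamma$ and no decoration has vertices on both sides of it. Columns $0$ and $\ell+1$ are also declared to be cuts. In a cut column, $\phi_\Gamma$ is a unit step. The cuts split a decorated interface into \emph{pieces}, which we consider up to translation. Each piece is given the horizontal edge that leaves it on the right (a fictitious one for the last piece).

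A piece $\ft$ has a width $W$, a rise $\Delta$, an energy $\cH(\ft)$ and a size $\|\ft\|=\cH(\ft)+\sum|A|$. Its weight is $q(\ft)=e^{-\beta\cH(\ft)-c_0|V(\ft)|}\prod\Psi(A)$, and the weight of a decorated interface is proportional to the product of these. A piece is a \emph{bulk} piece if its decorations lie between its two cuts. Only the first and last pieces can fail to be bulk. Put
\[
\hat q(\ft)=q(\ft)\,e^{(\beta+c_0)W+\lambda\Delta}\,.
\]
The \emph{flat} piece, a single undecorated horizontal edge, has $\hat q=1$.

\begin{lemma}\label{lem:pieces}
For every column $k$, the $\sP$-probability that $\ft$ is the piece starting at $k$ is at most $\hat q(\ft)$. Moreover, with $c_2=c_1/4$,
\begin{equation}\label{eq:sum}
\sum_\ft\hat q(\ft)^{1/2}e^{c_2\|\ft\|}\le C\,.
\end{equation}
\end{lemma}
\begin{proof}
Replace $\ft$ by $W$ flat pieces and shift everything to its right by $-\Delta$. This map is injective, so the probability is at most $q(\ft)e^{(\beta+c_0)W}\Upsilon_{b-a-\Delta}/\Upsilon_{b-a}$. By \eqref{eq:mode}, this is at most $\hat q(\ft)$.

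For \eqref{eq:sum}, trace the flow of $\ft$ by a walk with $u,d,l,r$ steps up, down, left and right. Then $W=r-l$, $\Delta=u-d$ and $\cH(\ft)\ge u+d+l+r$. Each of the $W-1$ inner columns is crossed by a leftward step or by a decoration. So for any $M\ge1$ we may multiply the summand by
\[
M^{1+l+\sum|A|-W}=M\cdot M^{2l-r+\sum|A|}\ge1\,.
\]
For fixed $M$, the sum over decorations then contributes at most $e^{\epsilon_\beta\cH(\ft)}$. What remains is at most $M$ times a sum over walks of products of step weights. These weights are at most $e^{-c_1/8}$ and $e^{-\beta/3}$ for the two vertical directions, $M^2e^{-\beta/2}$ for a left step and $3/M$ for a right step. If we choose $M$ large and then $\beta$ large, their total is bounded away from $1$, and the sum converges.
\end{proof}

\begin{lemma}\label{lem:fluct}
Let $Y$ be the stationary process in $D$ with boundary condition $\xi_{a,b}$. Consider the segment joining the source to the sink. At a fixed time, with probability at least $1-e^{-c\log^2\ell}$, we have $Y=Z^D$ at all sites more than $C\sqrt\ell\log\ell$ below this segment, and $Y=Z^D+1$ at all sites that far above it.
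\end{lemma}
\begin{proof}
By \eqref{eq:sum}, $\sum_\ft\hat q(\ft)e^{2c_2\|\ft\|}\le C$. Choose $F\ge0$ so that $\mathsf Q(\ft)=\hat q(\ft)e^{-FW}$ is a probability on bulk pieces. Under $\mathsf Q$ the size has an exponential tail, and the flat piece has probability $e^{-F}\ge c$. Let $u_n$ be the probability that a partial sum of the widths of i.i.d.\ $\mathsf Q$-pieces equals $n$. From $\sum_{i\le n}u_{n-i}\,\mathsf Q(W>i)=1$ and $u_n\ge u_{n-i}e^{-Fi}$ we get $u_n\ge c$.

Give each decorated interface from the source, with any endpoint, the mass $\prod\hat q(\ft)e^{-FW}$. The total mass is at least $u_{\ell+1}\ge c$, and the mass of those with rise $j$ is proportional to $\Upsilon_je^{\lambda j}$. Let $\theta=\mathsf Q(\Delta)/\mathsf Q(W)$. Call an interface \emph{bad} if some piece has size above $\log^2\ell$, or if some partial sum of $\Delta-\theta W$ over the pieces other than the first and last exceeds $\sqrt\ell\log\ell$ in absolute value.

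Sum over the number of pieces and drop the constraint on the total width. Bernstein's inequality then bounds the bad mass by $e^{-c\log^2\ell}$. The other interfaces have rise $O(\ell)$, so by \eqref{eq:mode} the rise $b-a$ carries mass at least $c/\ell$. Thus $\sP(\text{bad})\le e^{-c\log^2\ell}$. An interface that is not bad stays within $C\sqrt\ell\log\ell$ of a line, hence of the segment. By \eqref{eq:strip}, the same holds under $\mu_{a,b}$.

Finally, $Y-Z^D$ takes values in $\{0,1\}$. The polymers contribute mean zero, so $\E[Y(x)-Z^D(x)]=\E\phi_\Gamma(x)$. If $\Gamma$ is not bad, then $\phi_\Gamma$ is $0$ at the sites below and $1$ at the sites above. In all cases $|\phi_\Gamma|\le\cH(\Gamma)$, which has second moment $O(\ell^2)$. Cauchy--Schwarz and a union bound over $x$ finish the proof.
\end{proof}

\subsection{The transport inequality}

\begin{proposition}\label{prop:transport}
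For every function $0\le f\le1$ of the heights in $D$,
\[
|\mu_{a+1,b+1}f-\mu_{a,b}f|\le\sqrt{\ell\,\Xi(\ell)\,\cE_{a+1,b+1}(f)}+\ell^{-10}\,.
\]
\end{proposition}
\begin{proof}
Call a decorated interface \emph{regular} if its excess energy is less than $\ell$ and all its pieces have size at most $C\log\ell$. By Lemma~\ref{lem:pieces}, for a suitable $C$ this fails with $\sP$-probability at most $\ell^{-20}$. Write $\phi=\phi_\Gamma$, and let $\Gamma^\uparrow$ and $\phi^\uparrow$ be the translates of $\Gamma$ and $\phi$ one unit upward. By \eqref{eq:strip}, the left side is at most
\begin{equation}\label{eq:goal}
\sE\Big[\ind_{\mathrm{regular}}\,\big|\rho_{\phi^\uparrow,U_{\Gamma^\uparrow}}f-\rho_{\phi,U_\Gamma}f\big|\Big]+O(\ell^{-20})\,.
\end{equation}
We will join these two states by a chain. The chain also flips the two boundary sites at which $\xi_{a,b}$ and $\xi_{a+1,b+1}$ differ. These two flips do not change the mean of $f$. Three boundary conditions thus occur, namely $\xi_{a,b}$, $\xi_{a+1,b}$ and $\xi_{a+1,b+1}$. By Lemma~\ref{lem:logconcave} and \eqref{eq:strip}, their partition functions are within a factor $2e^\beta$ of each other. Let $\overline\cD_x$ be the sum of the three corresponding forms $\cD_x(f)$.

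\smallskip\noindent\emph{Step 1: the chain.}
Let $0=k_0<\cdots<k_I=\ell+1$ be the cuts. In column $k_i$, the functions $\phi$ and $\phi^\uparrow$ differ at a single site $y_i$. For $0<i<I$, let $\phi_i$ equal $\phi^\uparrow$ to the left of column $k_i$ and $\phi$ elsewhere. Let $U_i$ consist of the complement of $D^*$, the corners of $y_i$, the vertices of $\Gamma^\uparrow$ to the left of $k_i$, and those of $\Gamma$ to its right. Put $(\phi_0,U_0)=(\phi,U_\Gamma)$ and $(\phi_I,U_I)=(\phi^\uparrow,U_{\Gamma^\uparrow})$.

To go from state $i-1$ to state $i$, first flip $y_{i-1}$. The columns $k_{i-1}$ and $k_i$ both carry unit steps, so Lemma~\ref{lem:straight} applies to the columns strictly between them. Use it to reach a staircase $g_0$ there, and use it again in reverse to go from $g_0$ to $\phi^\uparrow$. If $i=I$, finish by flipping $y_I$. Insert clearings as described after that lemma.

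Let $\ft$ be the $i$th piece. Call the part of $\Gamma^\uparrow$ to the left of $k_{i-1}$, together with the part of $\Gamma$ to the right of $k_i$, the \emph{base}. The $i$th portion of the chain has $O(\|\ft\|^4)$ steps. Each of its states $(\psi,U)$ is obtained from the base by adding a local current and a local set of $O(\|\ft\|)$ vertices. These local data depend only on $\ft$, its position and the number of the step. (A clearing at a vertex of the base is void.)

Before and after the use of Lemma~\ref{lem:straight}, the current consists of the shifted and unshifted parts of $\Gamma$, with at most one unit of flow added on one vertical edge to join them. By regularity, all flows in $\Gamma$ have size $O((\log\ell)^{1/p})$. Since the lemma never raises the energy, all states satisfy
\begin{equation}\label{eq:barrier}
e^{\beta\cH(\psi)}\le\Xi(\ell)\,e^{\beta\cH(\Gamma)}\,.
\end{equation}

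\smallskip\noindent\emph{Step 2: comparison of weights.}
Let $F_{k,\ft}$ be the event that the interface is regular and $\ft$ is its piece starting at $k$. Let $\Gamma^*$ be the interface formed by the base and the current of $g_0$. Replace $\ft$ by this undecorated current, shift the decorations on its left upward by one, and sum over all the decorations outside $\ft$. Since $q(\ft)\le e^{-\beta\cH(\ft)}$, this and \eqref{eq:strip} give
\begin{align*}
\sP(\Gamma,F_{k,\ft})&\le e^{\epsilon_\beta\|\ft\|}\,e^{\beta(\cH(\Gamma^*)-\cH(\Gamma))}\,\frac{q(\Gamma^*)}{\Upsilon_{b-a}}\\
&\le2e^{\epsilon_\beta\|\ft\|}\,e^{-\beta\cH(\Gamma)}\,\frac{\cZ_{U_{\Gamma^*}}}{\cZ^{a,b}}\,.
\end{align*}
For each state $(\psi,U)$ in this portion of the chain, $|U\setminus U_{\Gamma^*}|=O(\|\ft\|)$. So $\cZ_{U_{\Gamma^*}}\le e^{\epsilon_\beta\|\ft\|}\cZ_U$ by \eqref{eq:tails}. With \eqref{eq:barrier}, we conclude that
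\begin{equation}\label{eq:density}
\sP(\Gamma,F_{k,\ft})\,\nu_U(\omega)\le\Xi(\ell)\,e^{\epsilon_\beta\|\ft\|}\,\mu(\psi+\omega)\,,
\end{equation}
where $\mu$ is the Gibbs measure with the boundary condition of $\psi$.

\smallskip\noindent\emph{Step 3: summation.}
By Lemma~\ref{lem:clear}, a clearing at $v$ changes the mean of $f$ by at most $\sum_xe^{-|x-v|}\cG^{1/2}$, where $\cG=\cG_x(\psi,U)$. A flip at $x\in D$ changes it by at most $\cG^{1/2}$, where now $\cG$ is the $\nu_U$-mean of the squared increment of $f$.

Fix $\ft$, whether it is first or last, the number of the step, and the position of $x$ relative to the piece. If the piece starts at $k$, then $x$ lies in column $k+\kappa$, where $\kappa$ is determined by these data. By \eqref{eq:density}, $\sE[\ind_{F_{k,\ft}}\cG]$ is a sum over $\Gamma$ and $\omega$ of terms, each at most $\Xi(\ell)e^{\epsilon_\beta\|\ft\|}$ times a term of $\overline\cD_x$.

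No term is used twice. Indeed, $x$ determines the position of the piece, hence the local current. Subtracting this from the current of $\psi+\omega$ leaves the base and the polymers of $\omega$, which are vertex-disjoint. The base is then recovered as the components of the source and the sink, and this determines $\Gamma$ and $\omega$.

By Lemma~\ref{lem:pieces} and two applications of Cauchy--Schwarz,
\begin{align*}
\sum_k\sE\big[\ind_{F_{k,\ft}}\cG^{1/2}\big]&\le\hat q(\ft)^{1/2}\sum_k\Big(\Xi(\ell)e^{\epsilon_\beta\|\ft\|}\sum_{x:\,x_1=k+\kappa}\overline\cD_x\Big)^{1/2}\\
&\le\hat q(\ft)^{1/2}e^{\epsilon_\beta\|\ft\|}\Big(\ell\,\Xi(\ell)\sum_x\overline\cD_x\Big)^{1/2}\,.
\end{align*}
Now sum over the relative position of $x$ with the weights $e^{-|x-v|}$, over the $O(\|\ft\|^4)$ steps, and over $\ft$ using \eqref{eq:sum}. The expectation in \eqref{eq:goal} is thus at most $(\ell\,\Xi(\ell)\sum_x\overline\cD_x)^{1/2}$.

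\smallskip\noindent\emph{Step 4: a single Dirichlet form.}
Consider the two sites of $D$ adjacent to $y_0$ and $y_I$. On the event that both have heights at most $(\log\ell)^{1/p}+2$ in absolute value, the three Gibbs measures agree up to a factor $\Xi(\ell)$. Each of the three measures lies stochastically between $\pi_D$ and its shift by $1$. Under $\pi_D$, a height $m$ next to the boundary requires a polymer of energy at least $|m|^p$ through a given vertex. So the event fails with probability at most $\ell^{-50}$ under each measure. With \eqref{eq:dir}, this gives $\sum_x\overline\cD_x\le\Xi(\ell)\cE_{a+1,b+1}(f)+\ell^{-40}$, which completes the proof.
\end{proof}

\begin{corollary}\label{cor:drag}
Let $\mu_k=\mu_{a+k,b+k}$ for $0\le k\le H$, all satisfying the assumptions of this section. Start from $\mu_0$, and run the dynamics for $\mu_1,\ldots,\mu_H$ in turn, each for time $\tau$. Then the final law $\nu$ satisfies, for every event $G$,
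\[
\nu(G)^2\le\mu_H(G)+H\big(\ell\,\Xi(\ell)/\tau+\ell^{-10}\big)\,.
\]
\end{corollary}
\begin{proof}
Let $f_H=\ind_G$ and $f_{k-1}=P^{(k)}_\tau f_k$, where $P^{(k)}$ is the semigroup for $\mu_k$. Let $e_k$ be the $\mu_k$-Dirichlet form of $f_{k-1}$, so that the form of $f_{k-1}^2$ is at most $4e_k$. With $K=\ell\,\Xi(\ell)$, Proposition~\ref{prop:transport} and \eqref{eq:dir} give
\[
\mu_{k-1}(f_{k-1}^2)\le\mu_k(f_k^2)-2\tau e_k+2\sqrt{Ke_k}+\ell^{-10}\le\mu_k(f_k^2)+\frac K{2\tau}+\ell^{-10}\,.
\]
Sum over $k$, and use $\nu(G)^2=\mu_0(f_0)^2\le\mu_0(f_0^2)$.
\end{proof}

\section{Motion by curvature and the upper bound in Theorem~\ref{thm:mix}}\label{sec:upper}

Let $\Lambda$ be a square and $Z=Z^\Lambda$. Call a process $X$ \emph{admissible} if, for some $B\subset\Lambda$, it follows the update rule at the sites of $B$ and satisfies $X\le Z$ at all other sites of $\Z^2$. We say that $x$ is \emph{below} a function $g$ if $x_2\le g(x_1)$. For a large scale $s$, set
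\[
\ell=\lceil s^{2/3}\log^2s\rceil\,,\quad w=\lceil s^{1/3}\log^3s\rceil\,,\quad h=\lceil s^{1/3}\log^5s\rceil\,,\quad T(s)=s^{4/3}\,\Xi(s)\,,
\]
where the constant in this $\Xi$ is fixed in the next proof.

\subsection{The local step}

\begin{proposition}\label{prop:local}
Let $z\in\Lambda$ be at distance at least $s/5$ from the top and bottom of $\Lambda$. Let $g$ be a function on $I=[z_1-2\ell,z_1+2\ell]$ with
\[
|g'|\le3\,,\qquad\frac1{10s}\le g''\le\frac{10}s\,,\qquad|z_2-g(z_1)|\le3w\,.
\]
For each $t_0$ there is an event of probability at least $1-s^{-30}$ on which the following holds for all admissible $X$, all $k\ge0$ and all $t\in[t_0,t_0+10T(s)]$. Suppose that during $[t_0,t)$, in the columns of $I$,
\begin{equation}\label{eq:hyp}
X\le Z+k\ \text{ below }g\,,\qquad X\le Z+k+1\ \text{ below }g+5h\,.
\end{equation}
Suppose also that either \textup{(a)} $t\ge t_0+T(s)$, or \textup{(b)} $X_{t_0}\le Z_{t_0}+k$ within distance $10\ell$ of $z$. Then $X_t(z)\le Z_t(z)+k$.
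\end{proposition}
\begin{proof}
Let $\fl$ be the affine function that agrees with $g$ at $z_1\pm\ell$. Then $\fl-g\le h$ on $I$, we have $\fl\le g$ at $z_1\pm(\ell+1)$, and $z$ is below $\fl-7w$. Define
\begin{align*}
R&=\{x\in\Lambda:|x_1-z_1|\le\ell,\ |x_2-\fl(x_1)|\le2h\}\,,\\
D&=\Lambda\cap\big(z+[-2\ell,2\ell]\times[-20\ell,20\ell]\big)\,.
\end{align*}
Note that $z\in R$, and that a vertical side of $D$ may lie on a wall of $\Lambda$. Let $a,b$ be the integer parts of $\fl$ on the two columns adjacent to $D$. For integers $0\le r\le2h$, let $Y^r$ be the stationary process in $D$ with boundary condition $\xi_{a-r,b-r}$. The results of \S\ref{sec:line} apply to these, with a width between $2\ell$ and $4\ell+1$.

Let $\ind^r$ be the indicator of the sites that are not below $\fl-r$. By Lemmas~\ref{lem:screen} and~\ref{lem:fluct} and \eqref{eq:times}, with probability $1-e^{-c\log^2s}$ we have, for all these $r$ and all times in $[t_0,t_0+10T(s)]$,
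\begin{equation}\label{eq:sandwich}
Z^D+\ind^{r-w}\le Y^r\le Z^D+\ind^{r+w}\ \text{ on }D\,,\qquad Z^D=Z\ \text{ on }R\cup\partial R\,.
\end{equation}

\smallskip\noindent\emph{Comparison.}
Work on this event. We claim that $X\le Y^w+k$ on $\partial R$ during $[t_0,t)$. Off $\Lambda$ this holds because $X\le0\le Y^w$. The sites of $\partial R$ that are below $\fl$ are also below $g$, so there $X\le Z+k\le Y^w+k$. At the remaining sites, $X\le Z+k+1=Y^w+k$. The same inequality holds on $R\setminus B$, by admissibility.

In case (b), monotonicity now gives $X\le Y^w+k$ in $R$ up to time $t$. We are done, since $Y^w(z)=Z(z)$.

In case (a), let $Y$ be the dynamics in $D$ with the boundary condition of $Y^w$, started at time $t_0$ from $Y^{h+w}_{t_0}$. Then $Y^w\le Y\le Y^{h+w}$. By \eqref{eq:hyp} and \eqref{eq:sandwich}, $X_{t_0}\le Y_{t_0}+k$ in $R$, so $X\le Y+k$ in $R$ up to time $t$. It suffices to show that, with probability $1-s^{-31}$,
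\begin{equation}\label{eq:target}
Y\le Z^D+\ind^{2w}\quad\text{at some time in }[t_0,t_0+T(s)]\,.
\end{equation}
Indeed, from that time on $Y\le Y^{3w}\le Z^D+\ind^{4w}$, and so $Y(z)=Z(z)$.

\smallskip\noindent\emph{One attempt.}
Put $N=50\ell$ and $\tau=10^4h\ell\,\Xi(\ell)$. An attempt starts a copy $\hat Y$ from $Z^D+\ind^{h+2w}$, with the boundary condition of $Y^w$, and runs it for time $(h+2w)\tau+N^2$. It \emph{succeeds} if $\hat Y\le Z^D+\ind^{2w}$ at the end. On \eqref{eq:sandwich} we have $Y\le\hat Y$, so a success implies \eqref{eq:target}. We claim that an attempt succeeds with probability at least $1/2$.

Start another copy $\check Y$ from $Y^{h+3w}$. Raise the endpoints of its boundary condition by one unit at the start of each period of length $\tau$, until the boundary condition is that of $Y^w$, and keep it fixed from then on. On \eqref{eq:sandwich} we have $\hat Y\le\check Y$, and always $Z^D\le\check Y\le Z^D+1$.

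Let $f(\eta)$ be the sum, over the sites of $D$ below $\fl-2w$, of $\eta_x$ truncated to $[-\ell,\ell]$. Let $P$ and $P^0$ be the time-$N^2$ kernels for the boundary conditions of $Y^w$ and $Z^D$. As $\pi_Df=0$, Lemma~\ref{lem:forget} gives $\E|P^0f(Z^D)|=o(1)$. The variable $Pf(Y^w)-P^0f(Z^D)$ is nonnegative, and its mean $\E[f(Y^w)-f(Z^D)]$ is $o(1)$ by Lemma~\ref{lem:fluct}. So $G=\{Pf>0.1\}$ has probability $o(1)$ under the law of $Y^w$.

By Corollary~\ref{cor:drag}, after the $h+2w$ periods we have, with probability at least $0.9$, both $Pf(\check Y)\le0.1$ and $P^0f(Z^D)\ge-0.1$. In that case, a time $N^2$ later, the nonnegative integer $f(\check Y)-f(Z^D)$ has conditional mean at most $0.2$. If it vanishes and $\|Z^D\|_\infty<\ell$, then $\check Y=Z^D$ below $\fl-2w$. So the success probability is at least $0.7-o(1)$, as claimed.

\smallskip\noindent\emph{Repetition.}
The outcome of an attempt is determined by $Z^D$ at its start and by the updates during it. Make $\lceil50\log s\rceil$ attempts, with pauses of length $N^2$. By \eqref{eq:boost}, all of them fail with probability at most $s^{-32}$. Their total duration is $h^2\ell\,\Xi(s)$, which is at most $T(s)$ for a suitable constant in its definition.
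\end{proof}

\subsection{Removing many levels at once}

\begin{lemma}\label{lem:sweep}
Let $\Lambda=\Lambda_N$ and $1\le n\le N$, and let $B$ be a set at distance at least $N/10$ from the complement of $\Lambda$. There is a time $t_*\le\Xi(N)(N^2+nN^{4/3})$ and an event of probability at least $1-N^{-20}$ on which the following holds. If $X$ is admissible with this $B$ during $[0,t_*]$ and $X_0\le Z_0+n$, then $X_{t_*}\le Z_{t_*}$.
\end{lemma}
\begin{proof}
By monotonicity, $X\le Z+n$ at all times. Take $s=N/2$ and $T=T(s)$, and let
\[
g_{j,k}(u)=u^2/N+jw+5kh-N-5nh\,.
\]
Call $[jT,(j+1)T]$ stage $j$, for $0\le j\le J=\lceil(2N+5nh)/w\rceil$. We claim that in stage $j$,
\begin{equation}\label{eq:stack}
X\le Z+k\ \text{ below }g_{j,k}\qquad\text{for all }0\le k<n\,.
\end{equation}
This suffices with $t_*=JT$, since all of $\Lambda$ is below $g_{J,0}$. For $j=0$ the claim is trivial, since no site of $B$ is below these curves.

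Suppose that \eqref{eq:stack} first fails at time $t$ in stage $j\ge1$, at level $k$ and site $z\in B$. Either $z$ is not below $g_{j-1,k}$, or $z$ was updated at time $t$ and has a neighbor that is not below $g_{j,k}$. In both cases $|z_2-g_{j-1,k}(z_1)|\le3w$. Now apply Proposition~\ref{prop:local}(a) with $g=g_{j-1,k}$ and $t_0=(j-1)T$. Since $g+5h=g_{j-1,k+1}$, the hypothesis \eqref{eq:hyp} holds before time $t$. This is a contradiction on the event of that proposition. There are at most $N^5$ choices of $(j,k,z)$, so a union bound completes the proof.
\end{proof}

\subsection{Removing a level next to the boundary}

\begin{proposition}\label{prop:peel}
Let $\Lambda=\Lambda_L$. With probability at least $1-L^{-20}$, the dynamics with zero boundary conditions started from $Z_0+\ind_\Lambda$ coalesces with $Z$ by time $\Xi(L)L^2$.
\end{proposition}
\begin{proof}
Let $s_0$ be a large integer depending only on $p$ and $\beta$. Let $K$ be the union of the four corner squares of $\Lambda$ of side $2s_0$.

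\smallskip\noindent\emph{Step 1: growth from the corners.}
Let $X$ start from $Z_0+\ind_{\Lambda\setminus K}$, so that $Z\le X\le Z+1$ at all times. We show that $X$ coalesces with $Z$ by time $\Xi(L)L^2$ with probability at least $1/2$. Let
\[
\cA_s=\{x\in\Lambda:(x_1+s)(x_2+s)\le2s^2\}\,.
\]
This is the part of $\Lambda$ below $g_s(u)=2s^2/(u+s)-s$. It increases with $s$ and is symmetric in the two coordinates. For $-s/100\le u\le s/2$ we have $|g_s'|\le3$, $1/s\le g_s''\le5/s$ and $0\le\partial_sg_s\le1$.

Put $s_{j+1}=\min\{s_j+w(s_j),0.8L\}$, $t_0=0$ and $t_{j+1}=t_j+T(s_j)$. Continue for $L$ further stages after $s_j$ reaches $0.8L$. We claim that $X=Z$ on $\cA_{s_j}$ during $[t_j,t_{j+1}]$ for all these $j$.

Consider a first failure, at a site $z$ in stage $j$. By symmetry we may assume $z_1\le z_2$; otherwise use Proposition~\ref{prop:local} with the coordinates exchanged. Put $s=s_{j-1}$, or $s=s_0$ if $j=0$. As in Lemma~\ref{lem:sweep}, $|z_2-g_s(z_1)|\le3w(s)$. Moreover $z_1\le0.42s$ and $0.4s\le z_2\le0.8L$, so $z$ is at distance at least $s/5$ from the top and the bottom. For $j\ge1$, Proposition~\ref{prop:local}(a) with $k=0$, started at $t_{j-1}$, excludes this failure. For $j=0$, part (b) excludes it, since $X_0=Z_0$ on $K$. The exceptional events have total probability at most $C\sum_js_j^{-28}$, which is below $1/20$ if $s_0$ is large.

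At most $s^{2/3}+1$ of the growing scales $s_j$ lie in $[s,2s]$, so the scale $0.8L$ is reached by time $\Xi(L)L^2$. The same argument applies at the other three corners. The four copies of $\cA_{0.8L}$ cover all sites within distance $L/6$ of the complement of $\Lambda$. So during the further stages, $X$ is admissible with $B$ the remaining central square. Lemma~\ref{lem:sweep} with $n=1$ then gives coalescence within a further time $\Xi(L)L^2$.

\smallskip\noindent\emph{Step 2: seeding the corners.}
Let $\sigma(\zeta)$ be the probability that the copies started from $\zeta$ and from $\zeta+\ind_{\Lambda\setminus K}$ coalesce by the time found in Step 1. We have shown that $\pi_\Lambda(\sigma)\ge1/2$. Now start $X$ from $Z_0+\ind_\Lambda$.

Consider an update at a site $x$ where $X$ and $Z$ agree on at least two neighbors. Let $F,F',F''$ be the conditional distribution functions at $x$ for $Z$, $X$ and $Z+1$. The likelihood ratio of $F''$ to $F'$ is nondecreasing and not constant. Hence, for every $m$,
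\[
F(m-1)=F''(m)<F'(m)\le F(m)\,.
\]
Taking $m=Z(x)$, we see that with positive probability the update leaves $Z(x)$ unchanged and makes $X(x)=Z(x)$.

Let $K^+=K\cup(\partial K\cap\Lambda)$. Order each corner square row by row, starting from the corner of $\Lambda$. Every site of $K$ then has two neighbors that come earlier or lie outside $\Lambda$. Consider the event that during $[0,1]$ no clock in $K^+\setminus K$ rings, the clocks in $K$ ring once each in this order, and each of these updates has the effect just described. Given $Z_0$, it depends only on the updates in $K^+$. Its conditional probability $\chi(Z_0)$ is positive and depends only on the restriction of $Z_0$ to $K^+$.

On this event, $X_1\le Z_1+\ind_{\Lambda\setminus K}$, and $Z_1$ is obtained by running the dynamics with $K^+$ frozen. That dynamics preserves both $\pi_\Lambda$ and $\chi$. So $X$ coalesces with $Z$ by time $\Xi(L)L^2$ with probability at least $\pi_\Lambda(\chi\sigma)$. By \eqref{eq:tails}, there is $\chi_0>0$, independent of $L$, with $\pi_\Lambda(\chi\ge\chi_0)\ge3/4$. Hence $\pi_\Lambda(\chi\sigma)\ge\chi_0/4$.

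\smallskip\noindent\emph{Step 3: repetition.}
Make $\lceil(100/\chi_0)\log L\rceil$ such attempts, each restarted from $Z+\ind_\Lambda$, with pauses of length $L^2$. Each restarted copy dominates the original one. By \eqref{eq:boost}, all attempts fail with probability at most $L^{-20}$.
\end{proof}

\subsection{Proof of the upper bound}\label{sec:proof-upper}
Let $\Lambda=\Lambda_L$ and $Z=Z^\Lambda$. Let $Z'$ be the stationary process with zero boundary conditions in the concentric square of side $3L$. By \eqref{eq:times} and \eqref{eq:tails}, with probability $1-L^{-20}$,
\begin{equation}\label{eq:low}
\|Z_t\|_\infty,\ \|Z'_t\|_\infty\le\tfrac12\log L\qquad\text{for all }0\le t\le L^4\,.
\end{equation}
Assume this, let $m=\lceil\log L\rceil$, and start $X$ from the constant $n$ in $\Lambda$. Then $X\ge Z$.

The process $X-m$ is admissible with respect to $Z'$, with $B=\Lambda$, and it starts below $Z'+n$. By Lemma~\ref{lem:sweep}, after time $\Xi(L)(L^2+nL^{4/3})$ we have $X\le Z'+m\le Z+2m$.

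If $X\le Z+k$ with $k\ge1$, then $X-(k-1)$ has nonpositive boundary conditions and lies below $Z+\ind_\Lambda$. By Proposition~\ref{prop:peel}, $X\le Z+k-1$ after a further time $\Xi(L)L^2$. Repeating this $2m$ times gives $X=Z$.

By symmetry, the same holds from the constant $-n$. Thus, with probability at least $1-L^{-10}$, all copies with initial heights in $[-n,n]$ have coalesced with $Z$ by time
\begin{equation}\label{eq:Tstar}
T_*=\Xi(L)\big(L^2+nL^{4/3}\big)\,.
\end{equation}
This proves the upper bound on $\tmix(L,n)$.\qed

\section{The lower bound and Proof of Theorem~\ref{thm:auto}}\label{sec:rest}

From now on, constants may depend on $p$ and $\beta$.

\subsection{Proof of the lower bound in Theorem~\ref{thm:mix}}
Let $r=\lceil\log^4L\rceil$, and place $M\ge L^2/(2r^2)$ disjoint $r\times r$ blocks in $\Lambda=\Lambda_L$, along a grid. Let $F(\eta)$ be the number of blocks in which most sites have $\eta_x\ge1$. Call a block \emph{critical} if the fraction of such sites is in $[\frac13,\frac23]$, and let $N_0$ be the number of critical blocks. An update changes $F$ by at most one, and only if it occurs in a critical block. We claim that
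\begin{equation}\label{eq:critical}
\pi_\Lambda(e^{N_0})\le2\,.
\end{equation}

Call a polymer large if $|\gamma|>\sqrt r$, and small otherwise. The total energy $N_1$ of the large polymers bounds the number of blocks on which they do not add up to a constant. In any other critical block $B$, the supports of the functions $\phi_\gamma$ for small $\gamma$ cover at least $r^2/3$ sites. Hence
\[
E_B:=r^{-1/2}\sum|\gamma|^2\ge r^{3/2}/3\,,
\]
where the sum is over small polymers whose support meets $B$. Let $N_2$ count the blocks that satisfy this inequality, so that $N_0\le N_1+N_2$.

By \eqref{eq:peierls}, for any numbers $a_\gamma\ge0$, the mean of $\prod_{\gamma\text{ present}}(1+a_\gamma)$ is at most $\exp(\sum a_\gamma e^{-\beta|\gamma|})$. This gives $\pi_\Lambda(e^{2N_1})\le2$. A small polymer meets at most four blocks and has $|\gamma|^2/\sqrt r\le|\gamma|$. So the same bound gives $\pi_\Lambda(\exp\sum E_B)\le\exp(\epsilon_\beta kr^{3/2})$ for a sum over any $k$ blocks. These $k$ blocks are thus all counted by $N_2$ with probability at most $\exp(-kr^{3/2}/4)$, whence $\pi_\Lambda(e^{2N_2})\le2$. Cauchy--Schwarz now yields \eqref{eq:critical}.

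Let $\nu_0$ be the law of $Z_0+\ind_\Lambda$ conditioned on having all heights at most $\log L$ in absolute value. By \eqref{eq:tails}, $\nu_0F\ge0.9M$ and $\pi_\Lambda F\le0.1M$. Shifting by one changes the energy only along the boundary, so the relative entropy of $\nu_0$ with respect to $\pi_\Lambda$ is at most $CL$.

Let $\nu_t=\nu_0P_t$, and let $f_t$ be its density with respect to $\pi_\Lambda$. The relative entropy decreases at rate at least $4\cE(\sqrt{f_t})$, so $\int_0^\infty\cE(\sqrt{f_t})\,dt\le CL$. By the entropy inequality and \eqref{eq:critical}, $\nu_t(N_0)\le CL$ for all $t$. Writing differences of $f_t$ as differences of squares and using Cauchy--Schwarz,
\[
\Big|\frac d{dt}\nu_tF\Big|=|\cE(f_t,F)|\le\cE(\sqrt{f_t})^{1/2}\big(2r^2\nu_t(N_0)\big)^{1/2}\,.
\]
Therefore $|\nu_tF-\nu_0F|\le CrL\sqrt t$, which is $o(M)$ for $t=L^2/\log^{25}L$. As $0\le F\le M$, the total variation distance between $\nu_t$ and $\pi_\Lambda$ is at least $0.7$. By convexity, the same holds for some starting point in the support of $\nu_0$.\qed

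\subsection{The model with confined heights}
A chain whose heights are restricted to an interval can be coupled with the unrestricted chain so that the two agree until the latter leaves the interval.

For the lower bound, the chain started from $\nu_0$ can be taken to lie between $Z$ and $Z+1$, up to an event of probability $o(1)$. By \eqref{eq:low} it then stays in $[-n,n]$. The confined equilibrium is within $o(1)$ of $\pi_\Lambda$, so the lower bound carries over.

For the upper bound, the confined chain started from the constant $n$ is dominated by the chain that keeps only the constraint $\eta\ge-n$. By \eqref{eq:low}, the latter agrees up to time $T_*$ with the chain $X\ge Z$ of \S\ref{sec:proof-upper}, except with probability $L^{-20}$. So its law at time $T_*$ is within $2L^{-10}$ of $\pi_\Lambda$. It follows that every height of the confined chain has mean at most $4nL^{-10}$ at that time. By symmetry, the means are at least $-4nL^{-10}$ when we start from $-n$. The two extremal copies therefore differ at time $T_*$ with probability at most $8nL^{-8}$. This completes the proof of Theorem~\ref{thm:mix}.\qed

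\subsection{Proof of Theorem~\ref{thm:auto}}
Let $\Lambda$ be a square of side $L$ centered at the origin. By Lemma~\ref{lem:screen} and \eqref{eq:times}, the processes $Z^\Lambda$ converge locally, as $L\to\infty$, to the stationary dynamics $\eta(t)$ on $\Z^2$. Moreover $\P(\eta_0(t)\ne Z^\Lambda_t(0))\le Ce^{-cL}$.

Take $n=L$ in general, and $n=\lfloor L^{2/3}\rfloor$ for the DG model. In both cases
\[
\pi_\Lambda(\|\eta\|_\infty>n)\le e^{-cL}\,.
\]
In the first case this follows from \eqref{eq:tails}. In the second it follows from \eqref{eq:pinnacle}, since FKG and monotonicity give $\pi_\Lambda(\eta_x\ge n)\le2^{4L}\pi(\eta_0\ge n)$.

Let $X$ be the copy in $\Lambda$ started at time $0$ from an independent sample of $\pi_\Lambda$. Then $X_t(0)$ is independent of $Z^\Lambda_0(0)$ and has mean zero. Divide time into rounds of length $T_*$, as in \eqref{eq:Tstar}. If $X$ and $Z^\Lambda$ both have heights in $[-n,n]$ at the start of a round, they coalesce during it with conditional probability at least $1/2$. Hence
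\[
\P(X_t\ne Z^\Lambda_t)\le2^{-L}+2Le^{-cL}\qquad\text{for }t\ge LT_*\,.
\]
The heights have bounded fourth moments, so H\"older's inequality gives $|\Cov(\eta_0(0),\eta_0(t))|\le Ce^{-cL}$ for such $t$. Finally, $LT_*=L^{10/3+o(1)}$ in general and $LT_*=L^{3+o(1)}$ for the DG model. Taking the largest $L$ with $LT_*\le t$ proves the theorem.\qed

\end{document}
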